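# Effective equidistribution on the whole expanding cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shi proved that translates of a piece of a horospherical orbit equidistribute when the translating element drifts away from the walls of the expanding cone. He obtained a rate only under the extra assumption that this element expands a whole horospherical subgroup of the given one. We prove exponential equidistribution, and multiple equidistribution of all orders, on the entire cone. The unipotent group need not be horospherical. For example, we obtain unique ergodicity with a polynomial rate for a two-dimensional unipotent group on every compact quotient of $\mathrm{SL}_n(\mathbb R)$, $n\ge3$.

## 1. Introduction

Let $G$ be a connected semisimple Lie group with finite centre, $\Gamma$ a lattice, $X=G/\Gamma$, and $m$ the invariant probability measure on $X$. Let $H\neq\{e\}$ be a connected normal subgroup without compact factors. **We assume throughout that the action of $H$ on $X$ has a spectral gap.** This is the setting of [Shi, Theorem 1.5]; for the reduction to finite centre see the proof of [Shi, Lemma 4.2]. If $G$ has no compact factors and $\Gamma$ is irreducible, then every simple factor of $G$ has a spectral gap [KS].

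### Previous results

Let $U$ be the unipotent radical of a parabolic subgroup of $H$ that is proper in each simple factor, and let $\mathfrak a$ be the Lie algebra of a maximal split torus in that parabolic. Shi's *expanding cone* $\mathfrak a_{\mathfrak u}^+$ consists of those $s\in\mathfrak a$ that have only positive eigenvalues on the $U$-fixed vectors of every nontrivial irreducible representation of $H$. Using work of Shah and Weiss [SW], which rests on Ratner's theorem, Shi showed that $e^s$-translates of pieces of $U$-orbits equidistribute as $s$ drifts away from the walls of this cone. Rates are known in the following cases.

* [Shi, Theorem 1.5], extending [KM12] and [KSW], gives exponential multiple equidistribution for translations $s_1,\dots,s_k$. It requires every increment $s_i-s_{i-1}$ to lie deep in the cone **and** to expand a fixed horospherical subgroup of $H$ contained in $U$. This restricted form is the one still used in [KN].
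* For a **compact** $U$-orbit and $k=1$, the second requirement is not needed: see [DKL] and [Shi, Theorem 1.6]. Shi left the case $k\ge2$ open.
* For a compact orbit of an **abelian** $U$, Björklund and Gorodnik [BG] treat all $k$. They require only that the $s_i$ be deep in the cone and far apart.

The second requirement excludes open sets of directions. For the upper unitriangular group in $\mathrm{SL}_5(\mathbb R)$, the element $\mathrm{diag}(1,6,-6,2,-3)$ lies in the cone, because its proper partial sums are positive. Neither it nor any nearby element expands a nontrivial horospherical subgroup contained in $U$.

In a complementary direction, polynomial rates are known on arithmetic quotients for horospherical subgroups of certain maximal semisimple subgroups; see [LMW], [LMWY], [Lin] and the references there. Those results do not cover the translates considered here, and ours do not imply them.

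### New results

From now on, $\mathfrak a\subset\mathfrak h$ is **any** commutative subalgebra that is ad-diagonalizable over $\mathbb R$, and $U\subset H$ is **any** connected Ad-unipotent subgroup normalized by $\exp\mathfrak a$.

Let $V$ be the sum of the nontrivial irreducible $H$-submodules of the exterior algebra $\bigwedge\mathfrak h$. Note that $\mathfrak h\subset V$. Let $\Omega$ be the finite nonempty set of weights of $\mathfrak a$ on the space $V^U$ of $U$-fixed vectors. Define the *depth*
$$\operatorname{dep}(s)=\min_{\beta\in\Omega}\beta(s)\qquad(s\in\mathfrak a).$$
This function is superadditive. In Shi's setting each $\beta\in\Omega$ is positive on $\mathfrak a_{\mathfrak u}^+$, so
$$\operatorname{dep}(s)\gg\operatorname{dist}(s,\partial\mathfrak a_{\mathfrak u}^+)\qquad(s\in\mathfrak a_{\mathfrak u}^+).\tag{1}$$

Fix a Euclidean norm on $\mathfrak g$ and the associated right-invariant metric on $G$. Test functions are real valued, and $\|\cdot\|_{\rm Lip}$ denotes the supremum norm plus the Lipschitz constant. Put $\operatorname{ht}(x)=\min\{\|\operatorname{Ad}g\|:x=g\Gamma\}\ge1$.

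**Theorem A.** There is $\delta>0$ such that for every compact $Q\subset U$, every Lipschitz $f$ on $U$ supported in $Q$, every bounded Lipschitz $\psi$ on $X$, and all $x\in X$ and $s\in\mathfrak a$,
$$\Big|\int_Uf(u)\psi(e^sux)\,du-m(\psi)\int_Uf\Big|\ll_Q\operatorname{ht}(x)\,\|f\|_{\rm Lip}\|\psi\|_{\rm Lip}\,e^{-\delta\operatorname{dep}(s)}.$$

**Theorem B.** Let $f$ be supported in $Q$, and let $f,\psi_1,\dots,\psi_k$ have Lipschitz norm at most $1$. Let $x_i\in X$, $s_i\in\mathfrak a$ and $s_0=0$. Put
$$I_l=\int_Uf(u)\prod_{i=1}^l\psi_i(e^{s_i}ux_i)\,du,\qquad\mathsf h=\max_i\operatorname{ht}(x_i).$$

(i) With $\delta>0$ and implied constants independent of $k$,
$$|I_k-I_{k-1}\,m(\psi_k)|\ll_Q k\,\mathsf h\,e^{-\delta\min_{0\le i<k}\operatorname{dep}(s_k-s_i)},\tag{2}$$
$$\Big|I_k-\int f\cdot\prod_im(\psi_i)\Big|\ll_Q k^2\,\mathsf h\,e^{-\delta\min_{1\le i\le k}\operatorname{dep}(s_i-s_{i-1})}.\tag{3}$$

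(ii) Suppose that every simple factor of $H$ has a spectral gap on $X$. Let $\Delta$ be the least of the numbers $\operatorname{dep}(s_i)$ and $\|s_i-s_j\|$, where $1\le i,j\le k$ and $i\ne j$. Then, for some $\delta_k>0$,
$$\Big|I_k-\int f\cdot\prod_im(\psi_i)\Big|\ll_{Q,k}\mathsf h\,e^{-\delta_k\Delta}.$$

By (1), estimate (3) contains [Shi, Theorem 1.5] and extends it to the whole expanding cone. The invariant measure on a compact $U$-orbit is the image of some $f\,du$ with $f\in C_c^\infty(U)$. Hence Theorem B also settles the case $k\ge2$ of [Shi, Theorem 1.6], with a constant depending on the orbit. For Lipschitz densities, part (ii) removes both compactness and commutativity from [BG].

The condition $\operatorname{dep}(s)\to\infty$ cannot be weakened in general. Take $H=G=\mathrm{SL}_n(\mathbb R)$, $\Gamma=\mathrm{SL}_n(\mathbb Z)$ and $\mathfrak a$ the full diagonal subalgebra. Each $\beta\in\Omega$ is the weight of an integral vector $v\in V^U$. All translates $e^sU\Gamma$ with $\beta(s)\le M$ lie in the closed null set $\{g\Gamma:gV_{\mathbb Z}\cap(0,e^M]v\neq\emptyset\}$.

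**Corollary C.** Let $n\ge3$, let $\Gamma$ be a cocompact lattice in $\mathrm{SL}_n(\mathbb R)$, and let $J$ be the nilpotent $n\times n$ Jordan block. There is $\delta>0$ such that, uniformly in $x\in X$ and $T\ge1$,
$$\frac1{T^3}\int_0^T\!\!\int_0^{T^2}\psi\big(e^{pJ+qJ^2}x\big)\,dq\,dp=m(\psi)+O\big(T^{-\delta}\|\psi\|_{\rm Lip}\big).$$

**Corollary D.** Let $w_0=0$, and let $w_1,\dots,w_p\in\mathfrak a$ satisfy $\operatorname{dep}(w_i-w_{i-1})>0$. For bounded Lipschitz $\psi_i$, any $x_i\in X$ and any $\varepsilon>0$, almost every $u\in U$ satisfies
$$\frac1T\int_0^T\prod_{i=1}^p\psi_i(e^{tw_i}ux_i)\,dt=\prod_{i=1}^pm(\psi_i)+o\big(T^{-1/2}\log^{3/2+\varepsilon}T\big).$$

This extends [Shi, Corollary 1.7 and Theorem A.1] to the whole cone.

We do not compute $\delta$. One step, Proposition 7, uses a compactness argument.

### Method

The usual thickening argument fails because $e^s$ also expands directions transverse to $U$. We show instead that translated orbits cannot concentrate on sets of positive codimension.

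Averaged over scales, the entropy of an almost $U$-invariant measure defines a submodular function on the subspaces of $\mathfrak h$. Its Harder–Narasimhan filtration consists of $U$-invariant subspaces, and positive depth means that these are expanded. This forces the entropy to grow. The spectral gap then gives equidistribution. No closing lemma or discretized projection theorem is needed.

Several ingredients are borrowed. The passage from high dimension to equidistribution is in the spirit of [LMW]. Submodularity and Brascamp–Lieb inequalities are used for dimension growth in [BH] and [Lin]. The filtration argument is modelled on the critical subspaces of [BCCT], and the averaging over scales on [HS].

Below, $c,C>0$ denote constants that may change from line to line. They depend only on the fixed groups and, in §§4–6, on the element $b$.

## 2. Preliminaries

Write $\mathfrak g=\mathfrak h\oplus\mathfrak h'$ as a sum of ideals, and put $d=\dim\mathfrak h$. Let $\mathfrak h_j$ be the simple ideals of $\mathfrak h$, and let $Z_j$ be the components of $Z\in\mathfrak h$. Let $B$ and $B'$ be the closed unit balls of $\mathfrak h$ and $\mathfrak h'$.

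### Mixing

For nilpotent $Z\in\mathfrak h$,
$$\Big|\int\phi(e^Zx)\psi(x)\,dm-m(\phi)m(\psi)\Big|\ll\|\phi\|_{\rm Lip}\|\psi\|_{\rm Lip}\big(1+\min_j\|Z_j\|\big)^{-c}.\tag{4}$$
If every simple factor has a spectral gap, then $\min$ may be replaced by $\max$.

This follows from the standard decay of matrix coefficients: in a unitary representation of a simple group with a spectral gap, coefficients of smooth vectors are bounded by $\|\operatorname{Ad}h\|^{-c}$ times Sobolev norms ([KM96, §2.4], [EMV, §6]). Indeed, the support of $L_0^2(X)$ in the unitary dual of $\prod_jH_j$ misses a product neighbourhood of the trivial representation. So $L_0^2(X)$ is a finite orthogonal sum of $H$-invariant subspaces, on each of which some $H_j$ has a gap. The other factors preserve the Sobolev norms along $H_j$. Now use $\|\operatorname{Ad}e^{Z_j}\|\gg(1+\|Z_j\|)^{1/d}$ and smooth the Lipschitz functions.

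### The cone

For $b\in\mathfrak a$, let $\mathfrak u_b$ be the sum of the eigenspaces of $\operatorname{ad}b$ in $\mathfrak u$ with positive eigenvalue, and let $U_b=\exp\mathfrak u_b$.

**Lemma 1.** Suppose $\operatorname{dep}(b)>0$.

(a) All eigenvalues of $b$ on $V^{U_b}$ are positive. That is, $b$ also has positive depth for the pair $(\mathbb Rb,U_b)$.

(b) The algebra $\mathfrak u_b$ projects nontrivially to every $\mathfrak h_j$.

(c) The weights of $\mathfrak a$ on $\mathfrak u_b$ span $\mathfrak a^*$.

*Proof.* (a) Let $v\in V^{U_b}$ be an eigenvector with eigenvalue $\chi$. By the Poincaré–Birkhoff–Witt theorem, the $\mathfrak u$-module generated by $v$ is generated by the nonpositive part of $\mathfrak u$. All its eigenvalues are therefore at most $\chi$. It contains a nonzero $U$-fixed vector, so $\chi\ge\operatorname{dep}(b)$.

(b) Otherwise $\mathfrak h_j\subset V^{U_b}$. This contradicts (a), since $\operatorname{ad}b$ has trace zero on $\mathfrak h_j$.

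(c) An element of $\mathfrak a$ killed by these weights lies in $V^{U_b}$ and commutes with $b$. It is zero by (a). ∎

**Lemma 2.** There is a finite set $\mathcal B\subset\mathfrak a$ of elements of positive depth with the following property. If $0<D\le\operatorname{dep}(s)$, then $s=Db+s'$ with $b\in\mathcal B$, $\operatorname{dep}(s')\ge0$, and $\alpha(s')\ge D\alpha(b)$ for every weight $\alpha$ of $\mathfrak u_b$.

*Proof.* The kernels of the weights of $\mathfrak u$ cut $\{\operatorname{dep}\ge0\}$ into finitely many closed polyhedral cones. On each cone, every such weight is either nonnegative or nonpositive. Fix finitely many generators of each cone.

Let $e_1,\dots,e_p$ be the generators of a cone containing $s$, and write $s=\sum c_ie_i$ with $c_i\ge0$. Put
$$M=1+\max_{\beta\in\Omega}\sum_i\beta(e_i),\qquad I=\{i:c_i\ge D/M\},\qquad b=\frac1{2M}\sum_{i\in I}e_i.$$
There are finitely many possible $b$. For each $\beta\in\Omega$, the inequality $\beta(s)\ge D$ forces $\beta(e_i)>0$ for some $i\in I$. Thus $\operatorname{dep}(b)>0$. Both $b$ and $s-2Db$ lie in the chosen cone, which gives the remaining assertions. ∎

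### Nondivergence

The next lemma adapts [Shi, Theorem 1.3] to general $U$.

**Lemma 3.** If $\operatorname{dep}(s)\ge0$, $Q\subset U$ is compact and $M\ge1$, then
$$|\{u\in Q:\operatorname{ht}(e^sux)>M\}|\ll_Q\operatorname{ht}(x)^CM^{-c}.$$

*Proof.* We use reduction theory in the following form. There are finitely many closed discrete $\Gamma$-invariant sets $\Lambda\subset\bigwedge\mathfrak g$, not containing $0$, such that
$$\operatorname{ht}(g\Gamma)\ll1+\max_\Lambda\max_{v\in\Lambda}\|gv\|^{-C}.\tag{5}$$
Each $\Lambda$ is of one of two types:

1. $\Lambda\cup\{0\}$ is a lattice in an ideal of $\mathfrak g$.
2. There is $r_0>0$ such that, for each $g$, at most one $v\in\Lambda$ up to sign has $\|gv\|<r_0$.

To obtain these sets, divide by the centre and the compact factors, and pass to a finite-index overlattice that is a product of irreducible lattices. This changes heights by bounded factors. Cocompact factors contribute nothing. A nonuniform factor of higher rank gives a set of type 1, by Margulis's arithmeticity theorem. A rank one factor gives a set of type 2, formed by the top exterior powers of the cuspidal nilradicals ([GR]; see [KW, Proposition 3.1]). The bound (5) follows from the covering by finitely many Siegel sets ([Bo], [GR]). On a Siegel set each simple root of the torus component is bounded above, and is bounded below by a constant times a power of $\min_v\|gv\|$.

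We may assume $Q=\exp B_0$, with $B_0\subset\mathfrak u$ a ball. As an $H$-module, $\bigwedge\mathfrak g$ is a sum of copies of $\bigwedge\mathfrak h$. Hence $s$ has nonnegative eigenvalues on $(\bigwedge\mathfrak g)^U$. Let $\pi$ be an $\mathfrak a$-equivariant projection onto this space.

The kernel of the seminorm $v\mapsto\sup_{u\in Q}\|\pi(uv)\|$ is $U$-invariant, because $Q$ is Zariski dense in $U$. It contains no nonzero fixed vector, so it is zero. Therefore
$$\sup_{u\in Q}\|e^suv\|\gg_Q\|v\|\qquad\Big(v\in\bigwedge\mathfrak g\Big).$$

Write $x=g\Gamma$ with $\|\operatorname{Ad}g\|=\operatorname{ht}(x)$, and put $h(z)=e^se^zg$ for $z\in\mathfrak u$. We can then choose a small $\rho\gg_Q\operatorname{ht}(x)^{-C}$ such that $\sup_{B_0}\|h(\cdot)v\|>\rho$ for all $v$ in the sets $\Lambda$, and for all nonzero wedge products of elements of a set of type 1. The maps $z\mapsto h(z)v$ are polynomials of bounded degree.

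For type 1, these are the hypotheses of [KM98, Theorem 5.2]. Its conclusion is
$$|\{z\in B_0:\min_{v\in\Lambda}\|h(z)v\|<\varepsilon\}|\ll_Q(\varepsilon/\rho)^c.\tag{6}$$

For type 2, we may assume $\varepsilon<\rho<r_0$. If $z\in B_0$ and $\|h(z)v\|<\varepsilon$, take the largest ball centred at $z$ on which $\|h(\cdot)v\|\le\rho$. This ball lies in $3B_0$, and on it no element of $\Lambda$ other than $\pm v$ becomes shorter than $\varepsilon$. By the Remez inequality, the set in (6) occupies a proportion $\ll(\varepsilon/\rho)^c$ of the ball. Besicovitch's covering theorem gives (6) again.

The lemma follows from (5) and (6). ∎

## 3. Entropy at the scale of a convex body

Write $\operatorname{KL}(\mu\|\mu')=\int\log\frac{d\mu}{d\mu'}\,d\mu$ and $\|\mu-\mu'\|=\sup_Y|\mu(Y)-\mu'(Y)|$. We use the following standard facts about probability measures.

* Pinsker's inequality: $\|\mu-\mu'\|^2\le\operatorname{KL}(\mu\|\mu')$.
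* Data processing: applying the same Markov kernel to $\mu$ and $\mu'$ does not increase $\operatorname{KL}$.
* If $\bar\mu=\int\mu_\theta\,d\theta$ is an average, then
$$\int\operatorname{KL}(\mu_\theta\|\mu')\,d\theta=\int\operatorname{KL}(\mu_\theta\|\bar\mu)\,d\theta+\operatorname{KL}(\bar\mu\|\mu').\tag{7}$$

Let $\mathcal M$ be the set of probability measures on $X$ with bounded density. For $\nu\in\mathcal M$, put $\mathcal E(\nu)=\operatorname{KL}(\nu\|m)\in[0,\infty)$. This quantity measures how concentrated $\nu$ is. It is $G$-invariant and convex, and on any segment it differs from the affine interpolation by at most $\log2$.

Haar measure on $H$ is denoted by $|\cdot|$. For a measure $\xi$ on $H$, the symbol $\|\xi\|_\infty$ denotes the supremum of its density.

**Lemma 4.** Let $\xi,\xi'$ be probability measures on $H$ supported in compact sets $P,P'$, with $\|\xi\|_\infty<\infty$. For $\nu\in\mathcal M$,
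$$\mathcal E(\xi*\nu)\le\mathcal E(\xi'*\nu)+\log\big(\|\xi\|_\infty\,|P'P^{-1}P|\big).$$

*Proof.* Let $\zeta$ be normalized Haar measure on $P'P^{-1}P$, and put $M=\|\xi\|_\infty|P'P^{-1}P|$. Write $p_\xi$ for the density of $\xi*\nu$, and similarly $p_\zeta$.

For $h\in P$ and $h'\in P'$ we have $h'h^{-1}\xi\le M\zeta$. Hence $p_\xi(hx)\le Mp_\zeta(h'x)$ for almost every $x$. Take logarithms and integrate against $d\xi(h)\,d\xi'(h')\,d\nu(x)$:
$$\mathcal E(\xi*\nu)\le\log M+\int\log p_\zeta\,d(\xi'*\nu).$$
The last integral is at most $\mathcal E(\xi'*\nu)$, since $\operatorname{KL}(\xi'*\nu\|\zeta*\nu)\ge0$. ∎

A *body* is a compact convex symmetric subset of $\mathfrak h$ with nonempty interior. For a small body $K$, let $\lambda_K$ be normalized Haar measure on $\exp K$, and set
$$E_\nu(K)=\mathcal E(\lambda_K*\nu).$$
For $h\in H$ we have
$$E_{h\nu}(K)=E_\nu(\operatorname{Ad}(h^{-1})K).\tag{8}$$

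Let $\mathcal K_\rho$ be the class of bodies with $\rho^{3/2}B\subset K\subset\rho B$. We always take $\rho$ smaller than a constant depending only on $H$. On $\rho B$ the errors in the Campbell–Hausdorff formula are $O(\rho^2)$. So for $K\in\mathcal K_\rho$, $n\le10$ and $h\in\exp(\rho B)$,
$$(\exp K)^n\subset\exp((n+1)K),\qquad\operatorname{Ad}(h)K\subset2K.\tag{9}$$
Also $|\exp K|\asymp\operatorname{vol}K$ for all small bodies.

**Lemma 5.** Let $\nu,\nu'\in\mathcal M$. The constants below do not depend on the measures or the bodies.

(a) If $K\subset K'$ and $K'\in\mathcal K_\rho$, then
$$-C\le E_\nu(K)-E_\nu(K')\le\log\frac{\operatorname{vol}K'}{\operatorname{vol}K}+C.$$

(b) When $\nu$ is replaced by $\nu'$, the difference in (a) changes by at most $C+2\|\nu-\nu'\|\log(\operatorname{vol}K'/\operatorname{vol}K)$.

(c) If $K_1,K_2,K_1+K_2\in\mathcal K_\rho$, then
$$E_\nu(K_1)+E_\nu(K_2)\le E_\nu(K_1+K_2)+E_\nu(K_1\cap K_2)+C.$$

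*Proof.* (a) Apply Lemma 4 in both directions and use (9).

(b) Put $\varepsilon=\|\nu-\nu'\|$. Write $\nu=(1-\varepsilon)\nu_0+\varepsilon\nu_1$ and $\nu'=(1-\varepsilon)\nu_0+\varepsilon\nu_1'$, with all measures in $\mathcal M$. Use that $\mathcal E$ is affine up to $\log2$, and apply (a) to $\nu_1$ and $\nu_1'$.

(c) This is a nearly commutative form of the Kaimanovich–Vershik inequality [KV]. Put $K_0=K_1\cap K_2$, $\lambda_i=\lambda_{K_i}$ and $\mu=\lambda_0*\nu$.

For $h\in\exp K_1$, the measure $\lambda_2^h=h\lambda_2h^{-1}$ is at most $C\lambda_{2K_2}$, by (9). With $\mu'=\lambda_{2K_2}*\lambda_1*\mu$, data processing gives
$$\operatorname{KL}(h\lambda_2*\mu\|\mu')\le C+\operatorname{KL}(\lambda_2^h*h\mu\|\lambda_2^h*\lambda_1*\mu)\le C+\operatorname{KL}(h\mu\|\lambda_1*\mu).$$
Integrate against $d\lambda_1(h)$ and use (7) on both sides:
$$\mathcal E(\lambda_2*\mu)-\mathcal E(\lambda_1*\lambda_2*\mu)\le C+\mathcal E(\mu)-\mathcal E(\lambda_1*\mu).$$

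Here $\mathcal E(\mu)=E_\nu(K_0)$, and Lemma 4 gives $E_\nu(K_i)\le\mathcal E(\lambda_i*\mu)+C$ for $i=1,2$. It remains to show that $\mathcal E(\lambda_1*\lambda_2*\mu)\le E_\nu(K_1+K_2)+C$. By Lemma 4 this follows from
$$\|\lambda_1*\lambda_2\|_\infty\ll\frac{\operatorname{vol}K_0}{\operatorname{vol}K_1\operatorname{vol}K_2}\le\frac{4^d}{\operatorname{vol}(K_1+K_2)}.$$
For the first inequality, any set $\exp K_1\cap g\exp K_2$ has a translate contained in $(\exp K_1)^2\cap(\exp K_2)^2\subset\exp(3K_0)$. For the second, note that $1_{2K_1}*1_{2K_2}\ge\operatorname{vol}K_0$ on $K_1+K_2$, and integrate. ∎

## 4. Positive depth decreases concentration

In this section and the next, **fix $b\in\mathfrak a$ with $\operatorname{dep}(b)>0$, and assume $U=U_b$.** Put
$$a_t=e^{tb},\qquad O=\exp(B\cap\mathfrak u),\qquad c_0=\frac{\operatorname{dep}(b)}{2d}.$$
Normalize Haar measure on $U$ so that $O$ has measure $1$.

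Let $\mathfrak h^\chi$ be the eigenspaces of $\operatorname{ad}b$, and let $\mathfrak h^{\le y}=\bigoplus_{\chi\le y}\mathfrak h^\chi$. Fix $L>c_0+\max|\chi|$.

**Lemma 6.** Let $r$ be a nonnegative, nondecreasing, $\operatorname{Ad}(U)$-invariant function on the subspaces of $\mathfrak h$. Suppose that $r(\mathfrak u)=0$ and
$$r(W+W')+r(W\cap W')\le r(W)+r(W')$$
for all $W,W'$. Then
$$\int_{-L}^Lr(\mathfrak h^{\le y})\,dy\ge(L+2c_0)\,r(\mathfrak h).$$

*Proof.* **A special case.** Suppose $r(W)=\dim W-\dim(W\cap W_*)$, where $W_*$ is a proper $U$-invariant subspace containing $\mathfrak u$. Let $y_1,\dots,y_l$ be the jumps, with multiplicity, of $y\mapsto\dim(W_*\cap\mathfrak h^{\le y})$. Let $v$ be the wedge product of a basis of $W_*$ adapted to this filtration. Then $v$ involves only eigenvalues of $b$ that are at most $\sum y_i$.

The vector $v$ is $U$-fixed. It is not $H$-fixed, since by Lemma 1(b) no proper ideal contains $\mathfrak u$. Its component in $V$ is therefore a nonzero element of $V^U$, and so $\sum y_i\ge\operatorname{dep}(b)$. Since $\operatorname{ad}b$ has trace zero, the integral equals
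$$L\operatorname{codim}W_*+\sum y_i\ge(L+2c_0)\operatorname{codim}W_*.$$

**The filtration.** For general $r$, we construct $U$-invariant subspaces $\mathfrak u=W_0\subsetneq\dots\subsetneq W_q=\mathfrak h$. Given $W_{i-1}\ne\mathfrak h$, put
$$\theta_i=\inf_{W\supsetneq W_{i-1}}\frac{r(W)-r(W_{i-1})}{\dim(W/W_{i-1})},\qquad g(W)=r(W)-r(W_{i-1})-\theta_i\dim(W/W_{i-1}).$$
On subspaces containing $W_{i-1}$, the function $g$ is nonnegative, submodular and $U$-invariant.

Let $k$ be the largest dimension in which $\inf g=0$. Then $k>\dim W_{i-1}$. Choose $\varepsilon>0$ with $g\ge2\varepsilon$ in all larger dimensions. Two distinct $k$-dimensional subspaces with $g<\varepsilon$ would have a sum with $g<2\varepsilon$, which is impossible. So there is exactly one such subspace, and we call it $W_i$. It is $U$-invariant and $g(W_i)=0$. Since $g\ge0$, it follows that $\theta_{i+1}\ge\theta_i$. Also $\theta_1\ge\theta_0:=0$.

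**Reduction to the special case.** For any $W$, submodularity gives
$$\begin{aligned}r(W\cap W_i)-r(W\cap W_{i-1})&\ge r((W\cap W_i)+W_{i-1})-r(W_{i-1})\\&\ge\theta_i\big(\dim(W\cap W_i)-\dim(W\cap W_{i-1})\big).\end{aligned}$$
Both inequalities are equalities for $W=\mathfrak h$. Summation by parts yields
$$r(W)\ge\sum_{i=1}^q(\theta_i-\theta_{i-1})\big(\dim W-\dim(W\cap W_{i-1})\big),$$
again with equality for $W=\mathfrak h$. Apply the special case to each term. ∎

Given large parameters $\sigma_0$ and $S$, define
$$\Phi_\nu(K)=\frac1S\int_{\sigma_0}^{\sigma_0+S}E_\nu(e^{-\sigma}K)\,d\sigma,\qquad\Phi(\nu)=\Phi_\nu(B),$$
$$\gamma(\nu)=\frac1S\big(E_\nu(e^{-\sigma_0-S}B)-E_\nu(e^{-\sigma_0}B)\big).$$
The number $\gamma(\nu)$ is the average codimension of $\nu$ over this range of scales. It is bounded, by Lemma 5(a).

**Proposition 7.** For every $\eta>0$, the following holds for all sufficiently large integers $\tau$. If $\sigma_0,S\ge\tau^2$, and $\nu\in\mathcal M$ satisfies $\|u\nu-\nu\|\le1/\tau$ for all $u\in O$, then
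$$\Phi(a_\tau\nu)\le\Phi(\nu)-c_0\tau\,\gamma(\nu)+\eta\tau.$$

*Proof.* Suppose not. Then there is a counterexample $(\nu,\sigma_0,S)$, depending on $\tau$, for each $\tau$ in an infinite set. All limits below are taken along a nonprincipal ultrafilter on this set. Put $\gamma=\lim\gamma(\nu)$.

Call a sequence of bodies $K=(K_\tau)$ *moderate* if $e^{-M\tau}B\subset K_\tau\subset e^{M\tau}B$ for some $M$ and all large $\tau$. In that case, for large $\tau$ and all $\sigma\ge\tau^2/2$, the body $e^{-\sigma}K_\tau$ belongs to $\mathcal K_\rho$ with $\rho=e^{-4\sigma/5}$. So Lemma 5 applies, and
$$F(K)=\lim\frac{\Phi_\nu(K_\tau)-\Phi_\nu(B)}\tau$$
is finite. It has the following properties.

* **(F1)** $F$ is nonincreasing under inclusion. It takes the same value on two sequences each of which is contained in a fixed multiple of the other.
* **(F2)** $F(K)+F(K')\le F(K+K')+F(K\cap K')$.
* **(F3)** $F(e^{t\tau}K)=F(K)-t\gamma$ for fixed $t\ge0$.

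The first two are Lemma 5(a) and (c). For the third, dilation shifts the range of integration by $t\tau$. On the two end intervals, the integrand equals $E_\nu(e^{-\sigma_0}B)+O(\tau)$ and $E_\nu(e^{-\sigma_0-S}B)+O(\tau)$ respectively. Hence $\Phi_\nu$ changes by $-t\tau\gamma(\nu)+O(\tau^2/S)$.

**A submodular function.** For a subspace $W\subset\mathfrak h$, put
$$K_W=B+e^{c_0\tau}(B\cap W),\qquad r(W)=-F(K_W)/c_0.$$
Then $r$ is nondecreasing, $r(0)=0$, and $r(\mathfrak h)=\gamma$. The body $K_W+K_{W'}$ is comparable to $K_{W+W'}$, with constants independent of $\tau$, and $K_W\cap K_{W'}\supset K_{W\cap W'}$. So (F1) and (F2) show that $r$ is submodular.

For fixed $u\in U$ we have $\|u^{-1}\nu-\nu\|=O_u(1/\tau)$, since $O$ generates $U$. By (8) and Lemma 5(b),
$$F(\operatorname{Ad}(u)K_W)-F(\operatorname{Ad}(u)B)=F(K_W).$$
Together with (F1), this gives $r(\operatorname{Ad}(u)W)=r(W)$.

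Next we check that $r(\mathfrak u)=0$. Fix $\sigma\ge\sigma_0$, and let $\zeta$ be normalized Haar measure on $\exp(e^{c_0\tau-\sigma}(B\cap\mathfrak u))\subset O$. Then $\|\zeta*\nu-\nu\|\le1/\tau$. Every set $\exp(e^{-\sigma}B)g$ has $\zeta$-measure $\ll e^{-c_0\tau\dim\mathfrak u}$. Consequently
$$\|\lambda_{e^{-\sigma}B}*\zeta\|_\infty\ll1/\operatorname{vol}(e^{-\sigma}K_{\mathfrak u}).$$
Lemma 4 and (9) now give $E_{\zeta*\nu}(e^{-\sigma}B)\le E_{\zeta*\nu}(e^{-\sigma}K_{\mathfrak u})+C$. By Lemma 5(b), the same holds for $\nu$ with a larger constant. Thus $r(\mathfrak u)=0$, and Lemma 6 applies to $r$.

**Boxes.** For an integer vector $\mathbf n=(n_\chi)$, put
$$\varphi(\mathbf n)=F\Big(\sum_\chi e^{c_0\tau n_\chi}(B\cap\mathfrak h^\chi)\Big).$$
Write $\wedge$ and $\vee$ for the coordinatewise minimum and maximum. For $\mathbf n\ge0$, properties (F1)–(F3) give
$$\varphi(\mathbf n)\le\varphi(\mathbf n\wedge\mathbf 1)+\varphi(\mathbf n\vee\mathbf 1)-\varphi(\mathbf 1)=\varphi(\mathbf n\wedge\mathbf 1)+\varphi((\mathbf n-\mathbf 1)\vee0).$$
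By iteration, $\varphi(\mathbf n)\le\sum_{k\ge1}\varphi(1_{\{n_\chi\ge k\}})$.

Take $n_\chi=\lfloor(L-\chi)/c_0\rfloor$. The corresponding box is contained in a fixed multiple of $e^{L\tau}\operatorname{Ad}(a_{-\tau})B$. Therefore
$$\begin{aligned}F(\operatorname{Ad}(a_{-\tau})B)&\le L\gamma-c_0\sum_{k\ge1}r(\mathfrak h^{\le L-kc_0})\\&\le L\gamma+c_0\gamma-\int_{-L}^Lr(\mathfrak h^{\le y})\,dy\ \le\ -c_0\gamma.\end{aligned}$$
The second inequality uses the monotonicity of $r$, and the third is Lemma 6.

On the other hand, by (8) and the choice of the counterexamples, the left side is at least $-c_0\gamma+\eta$. This is a contradiction. ∎

## 5. Translates avoid sets of positive codimension

**Proposition 8.** For every $\kappa\in(0,1)$ there are $N,\varepsilon_0>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, let $R$ be sufficiently large in terms of $\kappa$ and $\varepsilon$, and put $T=NR$. Suppose that $\operatorname{ht}(x)\le e^{\varepsilon R}$, that $Y\subset X$ is closed, and that
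$$m(Y^+)\le e^{-\kappa R},\qquad\text{where }Y^+=\exp(3e^{-R}B)\exp(e^{-\varepsilon R}B')\,Y.$$
Then the set $A=\{u\in O:a_Tux\in Y\}$ has measure at most $e^{-\varepsilon R}$.

*Proof.* Suppose $|A|>e^{-\varepsilon R}$. We run the measure carried by $A$ backwards in time, smoothing along $U$ at each step, and show that $\Phi$ exceeds its largest possible value.

Put $\eta=c_0\kappa/30$ and $N=4d/\eta$. We choose the integer $\tau$ large in terms of $\eta$, then $\varepsilon_0$ small, and finally $R$ large. Define $\Phi$ and $\gamma$ using $\sigma_0=\varepsilon R$ and $S=2R$.

**Step 1: the backward chain.** Let $t_n=T-n\tau$ for $0\le n\le n_*=\lfloor T/\tau\rfloor$. Define probability densities on $U$ by
$$w_0=1_A/|A|,\qquad w_{n+1}=\int_O(a_{-t_{n+1}}va_{t_{n+1}})\,w_n\,dv,$$
where $U$ acts on densities by left translation. Then $\|w_n\|_\infty\le e^{\varepsilon R}$. Since $U=U_b$, the diameters of the sets $a_{-t_n}Oa_{t_n}$ have bounded sum. So all $w_n$ are supported in a compact set $O_1\subset U$ that is independent of $\tau,\varepsilon,R$.

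Put $\iota_n=\int w_n\log w_n-\int w_{n+1}\log w_{n+1}$. Expanding the logarithm shows that
$$\iota_n=\int_O\operatorname{KL}\big((a_{-t_{n+1}}va_{t_{n+1}})w_n\,\|\,w_{n+1}\big)\,dv\ge0.$$
The sum telescopes, and Jensen's inequality gives
$$\sum_n\iota_n\le\varepsilon R+\log|O_1|\le2\varepsilon R.\tag{10}$$

Let $\lambda'$ be normalized Haar measure on $\exp(e^{-\varepsilon R}B')$, a point mass if $\mathfrak h'=0$. It commutes with $H$. Choose $\rho_*>0$ so small that $\operatorname{Ad}(a_Tu)\rho_*B\subset e^{-R}B$ for all $u\in O$. Set
$$\mu=\lambda'*\lambda_{\rho_*B}*\delta_x\in\mathcal M,\qquad\nu_n=\int_U(a_{t_n}u\mu)\,w_n(u)\,du,\qquad\nu_n'=a_{-\tau}\nu_n\quad(n<n_*\text{ for }\nu'_n).$$
Then $\nu_{n+1}=\int_Ov\nu_n'\,dv$. By data processing,
$$\int_O\operatorname{KL}(v\nu_n'\|\nu_{n+1})\,dv\le\iota_n.\tag{11}$$

For $\sigma\ge R$, the measure $\lambda_{e^{-\sigma}B}*\nu_0$ is supported in $Y^+$, so $E_{\nu_0}(e^{-\sigma}B)\ge\kappa R$. These $\sigma$ make up at least half of the range of integration. Hence
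$$\Phi(\nu_0)\ge\kappa R/2.\tag{12}$$

**Step 2: the coarsest scale.** Let $\nu$ be any $\nu_n$ or $\nu_n'$. Then $\nu=\lambda'*\bar\nu$, where $\bar\nu$ is the law of $a_tux'$ for some $t\ge0$. Here $u$ has density $w_n$, and $x'$ is independent of $u$ with $\operatorname{ht}(x')\ll e^{\varepsilon R}$. Lemma 3 gives $\bar\nu\{\operatorname{ht}>M\}\ll e^{C\varepsilon R}M^{-c}$. Thus $\int\log\operatorname{ht}\,d\bar\nu\le C\varepsilon R$.

On a fixed bounded subset of $G$, the map $g\mapsto gy$ has multiplicity $\ll\operatorname{ht}(y)^C$. So $\lambda_{e^{-\varepsilon R}B}*\lambda'*\delta_y$ has density $\ll e^{\varepsilon R\dim G}\operatorname{ht}(y)^C$. By convexity,
$$E_\nu(e^{-\sigma_0}B)\le C_1\varepsilon R,$$
with $C_1$ independent of $\tau,\varepsilon,R$. Require $C_1\varepsilon_0\le\kappa/40$. For large $R$, Lemma 5(a) then gives
$$\Phi(\nu)\le3dR,\qquad2R\,\gamma(\nu)\ge\Phi(\nu)-\kappa R/40-C.\tag{13}$$

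**Step 3: one step of the chain.** Let $K=e^{-\sigma}B$. By (7), (11) and data processing,
$$E_{\nu_{n+1}}(K)\ge\int_OE_{v\nu_n'}(K)\,dv-\iota_n.$$
Using (8) and Lemma 5(a), we obtain
$$\Phi(\nu_{n+1})\ge\Phi(\nu_n')-C_0-\iota_n,\qquad|\Phi(\nu_n')-\Phi(\nu_n)|\le C_0\tau,\tag{14}$$
with $C_0$ independent of $\tau,\varepsilon,R$. Fix $\tau\ge C_0/\eta$ large enough for Proposition 7.

By (11) and Pinsker's inequality, $\int_O\|v\nu_n'-\nu_{n+1}\|\,dv\le\sqrt{\iota_n}$. For $u$ in a fixed neighbourhood of the identity, $|O\cap Ou^{-1}|\ge1/2$. Average the inequality
$$\|u\nu_n'-\nu_n'\|\le\|vu\nu_n'-\nu_{n+1}\|+\|v\nu_n'-\nu_{n+1}\|$$
over $v\in O\cap Ou^{-1}$. This gives $\|u\nu_n'-\nu_n'\|\le4\sqrt{\iota_n}$. Taking products of boundedly many such $u$, we get $\|u\nu_n'-\nu_n'\|\le C\sqrt{\iota_n}$ for all $u\in O$. So there is $\iota_*=\iota_*(\tau)>0$ such that Proposition 7 applies to $\nu_n'$ whenever $\iota_n\le\iota_*$.

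Now suppose that $\Phi(\nu_n)\ge\kappa R/4$. By (13) and (14), $\gamma(\nu_n')\ge\kappa/10$ for large $R$. There are two cases.

* If $\iota_n\le\iota_*$, then Proposition 7 and $\nu_n=a_\tau\nu_n'$ give $\Phi(\nu_n')\ge\Phi(\nu_n)+2\eta\tau$. By (14), $\Phi(\nu_{n+1})\ge\Phi(\nu_n)+\eta\tau-\iota_n$.
* If $\iota_n>\iota_*$, then (14) alone gives $\Phi(\nu_{n+1})\ge\Phi(\nu_n)-2C_0\tau-\iota_n$.

Put $C_2=1+(\eta+2C_0)\tau/\iota_*$. In both cases,
$$\Phi(\nu_{n+1})\ge\Phi(\nu_n)+\eta\tau-C_2\iota_n.\tag{15}$$

**Step 4: conclusion.** Require also $2C_2\varepsilon_0\le\kappa/4$. By (10), (12), (15) and induction,
$$\Phi(\nu_n)\ge\kappa R/2+n\eta\tau-C_2\sum_{i<n}\iota_i\ge\kappa R/4+n\eta\tau\qquad(n\le n_*).$$
Thus $\Phi(\nu_{n_*})\ge\eta(T-\tau)=4dR-\eta\tau$. For large $R$ this contradicts (13). ∎

## 6. Proof of Theorem A

We return to a general pair $(\mathfrak a,U)$. We may assume that $m(\psi)=0$ and that $f$ and $\psi$ have Lipschitz norm at most $1$.

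**Lemma 9.** Let $\operatorname{dep}(b)>0$. There are $\delta_b>0$ and, for all large $D$, probability measures $\omega_D$ on a fixed compact subset of $U_b$, such that
$$\Big|\int\psi(e^{Db}vx)\,d\omega_D(v)\Big|\ll e^{-\delta_bD}\qquad\text{whenever }\operatorname{ht}(x)\le e^{\delta_bD}.$$

*Proof.* By Lemma 1(a), the results of §§4–5 apply to the pair $(\mathbb Rb,U_b)$. We use their notation. For large $t$, put
$$\phi(y)=\int_O\psi(a_tvy)\,dv.$$

For independent uniform $v,v'\in O$, the vector $Z=\log(v'v^{-1})\in\mathfrak u_b$ has a bounded, compactly supported density. Let $\chi_0>0$ be the least eigenvalue of $\operatorname{ad}b$ on $\mathfrak u_b$. By Lemma 1(b), outside an event of probability $O(e^{-\chi_0t/2})$, we have $\|Z_j\|\ge e^{-\chi_0t/2}$ for all $j$. In that case $\|\operatorname{Ad}(a_t)Z_j\|\gg e^{\chi_0t/2}$. Expanding the square and applying (4), we find $c_1\in(0,1)$ with
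$$\|\phi\|_{L^2(m)}^2\ll e^{-c_1t}.$$

Since $\mathfrak h'$ commutes with $\mathfrak h$, there is $C_3>0$ such that
$$|\phi(e^Ze^{Z'}y)-\phi(y)|\le Ce^{C_3t}\|Z\|+\|Z'\|\qquad(Z\in\mathfrak h,\ Z'\in\mathfrak h').$$

Put $R=(C_3+1)t$ and $\kappa=c_1/(2C_3+2)$. Take $N,\varepsilon_0$ from Proposition 8, and let $\varepsilon=\min\{\varepsilon_0,\kappa/4\}$. Let $Y=\{|\phi|\ge3e^{-\varepsilon R}\}$. For large $t$ we have $|\phi|\ge e^{-\varepsilon R}$ on $Y^+$. Chebyshev's inequality gives
$$m(Y^+)\le Ce^{2\varepsilon R-2\kappa R}\le e^{-\kappa R}.$$

If $\operatorname{ht}(x)\le e^{\varepsilon R}$, Proposition 8 therefore yields
$$\Big|\int_O\phi(a_{NR}ux)\,du\Big|\le4e^{-\varepsilon R}.$$
This is the assertion with $D=t+NR$, which is a fixed multiple of $R$, and with $\omega_D$ the law of $(a_{-NR}va_{NR})u$ for independent uniform $u,v\in O$. ∎

Now let $D=\operatorname{dep}(s)$, which we may assume is large. Write $s=Db+s'$ as in Lemma 2. There are only finitely many $b$, so all constants below are uniform.

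For $v$ in the support of $\omega_D$, the element $e^{-s'}ve^{s'}$ is within $O(e^{-cD})$ of the identity. Substitute $u\mapsto(e^{-s'}ve^{s'})u$ and average over $v$, as in [KM12]:
$$\int f(u)\psi(e^sux)\,du=\int f(u)\int\psi(e^{Db}v\,e^{s'}ux)\,d\omega_D(v)\,du+O_Q(e^{-cD}).$$

By Lemma 9, the inner integral is $O(e^{-\delta_bD})$ unless $\operatorname{ht}(e^{s'}ux)>e^{\delta_bD}$. By Lemma 3, these exceptional $u\in Q$ have measure $\ll_Q\operatorname{ht}(x)^Ce^{-cD}$.

So the left side is $\ll_Q\operatorname{ht}(x)^Ce^{-cD}$, where we may take $C\ge1$. It is also $\ll_Q1$. Interpolating between the two bounds gives $\ll_Q\operatorname{ht}(x)e^{-cD/C}$. ∎

## 7. Multiple equidistribution and the corollaries

### Proof of Theorem B(i)

Let $D=\min_{0\le i<k}\operatorname{dep}(s_k-s_i)$. We may assume $D>0$.

By Lemma 1(b), the projection of $\mathfrak u$ to each $\mathfrak h_j$ is nonzero. It is invariant under $\mathfrak a$ and $U$, so it contains a nonzero $U$-fixed weight vector. The weight of this vector lies in $\Omega$. Lift it to a vector of the same weight in $\mathfrak u$.

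Fix a linear combination $Z$ of these lifts with $Z_j\ne0$ for all $j$. Then
$$\|\operatorname{Ad}(e^{s_i-s_k})Z\|\ll e^{-D}\qquad(0\le i<k).$$

For $1\le\ell\le e^D$, put
$$\tilde\psi(y)=\frac1\ell\int_0^\ell\psi_k(e^{tZ}y)\,dt-m(\psi_k).$$
Then $\|\tilde\psi\|_{\rm Lip}\ll\ell^d$, and (4) gives $\|\tilde\psi\|_{L^2}\ll\ell^{-c}$.

In $I_k$, substitute $u\mapsto\exp(t\operatorname{Ad}(e^{-s_k})Z)u$ and average over $t\in[0,\ell]$. The function $f$ and each of the first $k-1$ factors change by $O(\ell e^{-D})$. Applying Theorem A to $|f|$ and $|\tilde\psi|$, we get
$$\begin{aligned}|I_k-I_{k-1}m(\psi_k)|&\ll_Q k\ell e^{-D}+\int|f(u)|\,|\tilde\psi(e^{s_k}ux_k)|\,du\\&\ll_Q k\ell e^{-D}+\ell^{-c}+\mathsf h\,\ell^de^{-\delta D}.\end{aligned}$$
Taking $\ell$ to be a small fixed power of $e^D$ proves (2). Estimate (3) follows by iterating (2) and using the superadditivity of depth. ∎

### Proof of Theorem B(ii)

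We adapt the induction of [BG]. The additional point is to find an averaging direction in which $f$ is almost constant.

The case $k=1$ is Theorem A. Let $k\ge2$ and $\Delta>0$. Apply Lemma 2 to $s_1$ with $D=\Delta$. Every weight $\alpha$ of the resulting $\mathfrak u_b$ satisfies $\alpha(s_1)\ge c\Delta$. By Lemma 1(c), one of them also satisfies $|\alpha(s_1-s_2)|\ge c\Delta$. Fix this $\alpha$ and a unit vector $Z\in\mathfrak u$ of weight $\alpha$.

Reorder the indices so that the numbers $y_i=\alpha(s_i)$ are nonincreasing. Then $y_1\ge c\Delta$ and $y_1-y_k\ge c\Delta$. Let $0<\theta\le c/(2k)$, and let $p<k$ be the first index with $y_p-y_{p+1}\ge2\theta\Delta$. Then
$$y_1-y_p\le2(k-1)\theta\Delta,\qquad y_p\ge2\theta\Delta.$$
Put $\ell_i=e^{\theta\Delta+y_i-y_p}$. For $i\le p$ we have $e^{\theta\Delta}\le\ell_i\le e^{2k\theta\Delta}$. For $i>p$ we have $\ell_i\le e^{-\theta\Delta}$.

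Substitute $u\mapsto\exp(te^{\theta\Delta-y_p}Z)u$ and average over $t\in[0,1]$. This gives
$$I_k=\int f(u)\,\Psi(u)\prod_{i>p}\psi_i(e^{s_i}ux_i)\,du+O_{Q,k}(e^{-\theta\Delta}),$$
where
$$\Psi(u)=\int_0^1\prod_{i\le p}\psi_i(e^{t\ell_iZ}e^{s_i}ux_i)\,dt.$$

Let $M=\prod_{i\le p}m(\psi_i)$, and expand $\int|f|(\Psi-M)^2\,du$. Each nonconstant term is an average of $p$-fold integrals. Their test functions are $\psi_i(e^{t\ell_iZ}\,\cdot)$ or $\psi_i(e^{t\ell_iZ}\,\cdot)\,\psi_i(e^{t'\ell_iZ}\,\cdot)$, which have Lipschitz norms $\ll\ell_i^{2d}$. The induction hypothesis, followed by (4) with $\max$ in place of $\min$, gives
$$\int|f|(\Psi-M)^2\,du\ll_{Q,k}\mathsf h\,e^{(4dk^2\theta-\delta_p)\Delta}+\int_0^1\!\!\int_0^1\big(1+|t-t'|e^{\theta\Delta}\big)^{-c}\,dt\,dt'.$$

Choose $\theta$ so that also $8dk^2\theta\le\min_{l<k}\delta_l$. The right side is then $\ll\mathsf h\,e^{-c\theta\Delta}$. By the Cauchy–Schwarz inequality, we may replace $\Psi$ by $M$ in the formula for $I_k$ with an error of the required form. The induction hypothesis for the remaining $k-p$ factors completes the proof. ∎

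### Proof of Corollary C

Take $H=G=\mathrm{SL}_n(\mathbb R)$, which has a spectral gap by property (T). Let
$$b=\mathrm{diag}(n-1,n-3,\dots,1-n),\qquad\mathfrak a=\mathbb Rb,\qquad\mathfrak u=\operatorname{span}(J,J^2).$$
Complete $b,J$ to an $\mathfrak{sl}_2$-triple $(b,J,J^-)$, spanning a subalgebra $\mathfrak s$.

We first show that $\mathfrak s$ and $J^2$ generate $\mathfrak{sl}_n$. The module $\operatorname{Sym}^2\mathfrak s$ is the sum of the Casimir line and the irreducible module generated by $J^2$. Hence the generated Lie algebra contains $b^2$ minus a scalar matrix. The consecutive diagonal entries of this matrix have pairwise distinct differences. Bracketing it repeatedly with $J$ and $J^-$ and taking linear combinations, we obtain all matrix units $E_{i,i+1}$ and $E_{i+1,i}$. These generate $\mathfrak{sl}_n$.

An eigenvector of $b$ in $V^U$ is a highest weight vector for $\mathfrak s$, so its eigenvalue is nonnegative. If the eigenvalue were zero, the vector would be killed by $\mathfrak s$ and $J^2$, hence by $\mathfrak{sl}_n$. This is impossible in $V$. Thus $\operatorname{dep}(b)>0$.

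Put $s=\frac12(\log T)b$. The average in the corollary equals
$$\int_{[0,1]^2}\psi\big(e^se^{pJ+qJ^2}e^{-s}x\big)\,dp\,dq.$$
Approximate the indicator of the square in $L^1$, with error $O(\varepsilon)$, by a function of Lipschitz norm $O(1/\varepsilon)$. Heights are bounded on $X$, so Theorem A gives the error $O(\varepsilon+\varepsilon^{-1}T^{-c})\|\psi\|_{\rm Lip}$. Take $\varepsilon=T^{-c/2}$. ∎

### Proof of Corollary D

We follow the argument of Rühr and Shi [Shi, Appendix]. By induction on $p$, we may assume $m(\psi_p)=0$. Put $F(u,t)=\prod_i\psi_i(e^{tw_i}ux_i)$, and let $f\in C_c^\infty(U)$ be a probability density.

For $t'\ge t\ge0$, apply (2) with $2p$ factors, the last of which is translated by $t'w_p$. By superadditivity, all the depths in (2) are $\gg t'-t$. Hence
$$\Big|\int F(u,t)F(u,t')f(u)\,du\Big|\ll e^{-c(t'-t)}.$$
By [KSW, Theorem 3.1], a bounded measurable process whose correlations are $O(e^{-c\min(t,\,t'-t)})$ has time averages $o(T^{-1/2}\log^{3/2+\varepsilon}T)$ almost surely. Countably many choices of $f$ cover $U$. ∎

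## References

[BCCT] J. Bennett, A. Carbery, M. Christ, T. Tao, *Finite bounds for Hölder–Brascamp–Lieb multilinear inequalities*, Math. Res. Lett. 17 (2010).

[BG] M. Björklund, A. Gorodnik, *Effective multiple equidistribution of translated measures*, arXiv:2105.05468.

[BH] T. Bénard, W. He, *Effective equidistribution of random walks on simple homogeneous spaces*, preprint (2025).

[Bo] A. Borel, *Introduction aux groupes arithmétiques*, Hermann, 1969.

[DKL] K. Dabbs, M. Kelly, H. Li, *Effective equidistribution of translates of maximal horospherical measures in the space of lattices*, arXiv:1604.04341.

[EMV] M. Einsiedler, G. Margulis, A. Venkatesh, *Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces*, Invent. Math. 177 (2009).

[GR] H. Garland, M. S. Raghunathan, *Fundamental domains for lattices in (R-)rank 1 semisimple Lie groups*, Ann. of Math. 92 (1970).

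[HS] M. Hochman, P. Shmerkin, *Local entropy averages and projections of fractal measures*, Ann. of Math. 175 (2012).

[KM96] D. Kleinbock, G. Margulis, *Bounded orbits of nonquasiunipotent flows on homogeneous spaces*, Amer. Math. Soc. Transl. 171 (1996).

[KM98] D. Kleinbock, G. Margulis, *Flows on homogeneous spaces and Diophantine approximation on manifolds*, Ann. of Math. 148 (1998).

[KM12] D. Kleinbock, G. Margulis, *On effective equidistribution of expanding translates of certain orbits in the space of lattices*, arXiv:math/0702433.

[KN] D. Kleinbock, V. Neckrasov, *Bounded trajectories of quasi-rays on homogeneous spaces and Diophantine approximation with weight functions*, arXiv:2607.17021.

[KS] D. Kelmer, P. Sarnak, *Strong spectral gaps for compact quotients of products of PSL(2,R)*, J. Eur. Math. Soc. 11 (2009).

[KSW] D. Kleinbock, R. Shi, B. Weiss, *Pointwise equidistribution with an error rate and with respect to unbounded functions*, Math. Ann. 367 (2017).

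[KV] V. Kaimanovich, A. Vershik, *Random walks on discrete groups: boundary and entropy*, Ann. Probab. 11 (1983).

[KW] D. Kleinbock, B. Weiss, *Modified Schmidt games and a conjecture of Margulis*, J. Mod. Dyn. 7 (2013).

[Lin] Z. Lin, *Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups*, arXiv:2511.15696.

[LMW] E. Lindenstrauss, A. Mohammadi, Z. Wang, *Effective equidistribution for some one parameter unipotent flows*, arXiv:2211.11099.

[LMWY] E. Lindenstrauss, A. Mohammadi, Z. Wang, L. Yang, *Effective equidistribution in rank 2 homogeneous spaces and values of quadratic forms*, arXiv:2503.21064.

[Shi] R. Shi, *Expanding cone and applications to homogeneous dynamics*, with an appendix joint with R. Rühr, arXiv:1510.05256.

[SW] N. Shah, B. Weiss, *On actions of epimorphic subgroups on homogeneous spaces*, Ergodic Theory Dynam. Systems 20 (2000).
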